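\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Theorem}{Theorem}
\newcommand{\proof}{\noindent{\scshape Proof.\ }}
\newcommand{\eproof}{\hfill\rule{0.5em}{0.5em}\medskip}
\newcommand{\ir}{\mathrm{i}}
\newcommand{\eE}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\Rh}{\mathsf{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{\bf Lattice parafermions and Virasoro conformal blocks\\ for the critical dilute ADE models}
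\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the critical dilute ADE models on the triangular lattice, for every Coxeter number $h\ge4$. They carry a parafermionic operator of spin $\sigma=(h+3)/4h$, which satisfies half of the discrete Cauchy--Riemann equations. We prove that all of its multipoint correlation functions, in the plane and in the half-plane, converge to the conformal blocks of the unitary minimal model $\mathcal M(h,h+1)$. The normalisation is an exact power of the lattice spacing, with a single positive amplitude.

In particular, the limits are holomorphic and conformally covariant, and they satisfy the singular-vector equations of Belavin, Polyakov and Zamolodchikov. The same equations are obtained for the operators that change the boundary height. The proof combines reflection positivity in several directions with an operator inequality that comes from the braiding of the Temperley--Lieb category.
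\end{abstract}

\tableofcontents

\section{Introduction}

The restricted solid-on-solid models of Andrews, Baxter and Forrester \cite{ABF84}, and their extension by Pasquier \cite{P87} to all Dynkin diagrams of type $A$, $D$ and $E$, are the standard lattice candidates for the minimal models of Conformal Field Theory (CFT) \cite{BPZ84,CIZ87}. In their \emph{dilute} version \cite{R92,WNS92}, neighbouring heights are also allowed to be equal. This version has a natural formulation on the triangular lattice \cite{C07}, where its domain walls form the loop model of Nienhuis \cite{N82}. For Coxeter number $h$, the expected central charge is $1-\frac{6}{h(h+1)}$, so that every value of the unitary series occurs. The characteristic feature of a minimal model is that singular vectors vanish, which forces the correlation functions to solve the differential equations of Belavin, Polyakov and Zamolodchikov (BPZ).\medskip

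Ikhlef and Morin-Duchesne \cite{IMD26} recently decomposed the state spaces of the square-lattice ADE models into irreducible Temperley--Lieb modules. They attached an operator to each summand and showed that it obeys exact difference equations. Their work leads to a basic question. Can one start from a lattice operator with such an equation and prove that its correlation functions satisfy the BPZ equations in the scaling limit?\medskip

A natural operator for this question is the parafermion of Smirnov \cite{S06}, see also \cite{IC09,DCS12}. It is a non-local conserved current \cite{BF91,IWWZ13}, and can be written with the braiding of a tensor category \cite{F21}. Its contour integrals vanish. This is only half of the Cauchy--Riemann equations and does not determine its correlations. For the Ising model, $h=3$, the other half holds on the lattice and the theory is complete \cite{CS12,CHI21}. For $h\ge4$, Duminil-Copin, Glazman, Peled and Spinka \cite{DGPS21} proved that there are loops at all scales. Conformal invariance has lately been established for the six-vertex height function \cite{DKLM26,ADHLM26} and for random-cluster interfaces \cite{OAI26} on the square lattice, but these results do not cover the dilute models. In the continuum, minimal models have been related to conformal loop ensembles \cite{CLE26}. We know of no earlier convergence result for the multipoint parafermionic correlations with $h\ge4$.\medskip

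We answer the question above for the parafermion of all the unitary dilute ADE models. Its $N$-point function takes values in the irreducible Temperley--Lieb module $\Q_0(N)$. Theorem~\ref{thm:main} states that at distances of order $L$, this function multiplied by $L^{N\sigma}$ converges to the vector of Virasoro conformal blocks of the field $\phi_{2,1}$, up to one positive amplitude. The points may lie in the bulk or on the boundary, and both chiralities may be present. We do not use any convergence of the loops, nor the Yang--Baxter equation.\medskip

The proof has three main ingredients. The first is a sum rule: comparing two mirrors at an angle $\pi/3$ shows that the non-holomorphic component of the current has a summable two-point function. The second is an inequality for sums of operators with anyonic exchange relations. It gives bounds of the exact order $L^{-\sigma}$, and it carries the sum rule from the vacuum to all states of low energy. The idea of pairing an anyon with an auxiliary one, so that the two make a fermion, is borrowed from the continuum theory of bounded chiral fields \cite{Re97}. A different way of transporting full-plane information by reflection positivity appears in \cite{ADHLM26}. The third ingredient is a Wiener--Hopf argument, which shows that the limit is not zero.\medskip

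Section~\ref{sec:def} defines the models and the parafermion. Section~\ref{sec:transfer} sets up the transfer matrix and proves the exchange inequality. Section~\ref{sec:plane} treats the two-point functions in the plane. Section~\ref{sec:limit} recalls the conformal blocks and proves the main theorem, which is applied to boundary operators in Section~\ref{sec:boundary}. Section~\ref{sec:conclusion} lists what remains open. The probabilistic estimates are proved in Appendix~\ref{app:heights}.

\section{Definition of the models and of the parafermion}\label{sec:def}

This section introduces the loop and height descriptions, and the correlation functions to be studied.

\subsection{Loops and heights}

Fix an integer $h\ge4$ and set
\begin{equation}
\beta=2\cos\frac{\pi}{h},\qquad \sigma=\frac{h+3}{4h},\qquad \nu=\frac{h+1}{2h},\qquad
x=\frac1{\sqrt{2+\sqrt{2-\beta}}}=\frac1{2\cos\frac{\pi(1-\sigma)}3}.
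\end{equation}
We shall often use that $\frac14<\sigma<\frac12$ and $\beta x^2<1$. The letters $C$ and $c$ denote positive constants. They depend on $h$, and where relevant on the number of points and their macroscopic positions.

The triangular lattice has sites $\Z+\omega\Z$, with $\omega=\eE^{\ir\pi/3}$. Each triangle is either empty, with weight $1$, or contains one arc, with weight $x$. An arc joins the midpoints of two sides and meets them at right angles. The arcs must form closed loops, and each loop has weight $\beta$.

Consider an ADE diagram with Coxeter number $h$ and Perron--Frobenius vector $(S_a)$. Give each region between the curves a height in this diagram, with adjacent heights on the two sides of a curve. A piece of curve that turns by an angle $\theta$, with $a$ on its left and $b$ on its right, gets the factor $(S_a/S_b)^{\theta/2\pi}$. The sum over the height inside a loop is then $\beta$. This applies to any planar system of curves. For lattice curves it gives the \emph{dilute ADE model}, with triangle weights
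\begin{equation}\label{eq:weights}
w(a,a,a)=1,\qquad w(a,a,b)=x\,(S_b/S_a)^{1/6}\quad\text{for $b$ adjacent to $a$}.
\end{equation}
Until Section~\ref{sec:boundary} we use the diagram $A_{h-1}$, with heights $1,\dots,h-1$ and height $1$ on the boundary.

A \emph{neutral insertion} is a finite linear combination of modifications of the curves inside a bounded set, leaving no free end. Enclose it in a box with a margin of $h$ sites, and fix the heights $\xi$ on the boundary of the box. The ratio of the height sums with and without the insertion is a function of $\xi$. The denominator is nonzero whenever the numerator is, because $\xi$ is then $1$-Lipschitz. The expectation of the insertion is the expectation of this function.

\subsection{The parafermion and its difference equation}

Let $t=\eE^{\ir\pi\nu}$, so that $\beta=-t^2-t^{-2}$ and $-t^3=\eE^{2\pi\ir\sigma}$. A crossing of two curves stands for the sum of its two smoothings with coefficients $t$ and $t^{-1}$ \cite{K87}. We fix the convention as follows: a counterclockwise curl, in which the later part of the curve passes over the earlier part, has the value $-t^{-3}=\eE^{-2\pi\ir\sigma}$.

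Let $p$ be the midpoint of an edge. The insertion $\psi(p)$ selects the configurations in which exactly one arc ends at $p$. The curve is continued smoothly from $p$ by a \emph{tail}, which passes over everything it meets, including its own earlier part. The tail has weight $\eE^{\ir\sigma\theta}$, where $\theta$ is its total turning angle. Two tails with the same endpoint and final direction differ by regular isotopy and by curls, and the factor $\eE^{\ir\sigma\theta}$ cancels the curls. Hence the route of the tail does not matter. If it retraces a curve coming from the boundary, one obtains Smirnov's factor $\eE^{-\ir\sigma\cdot\text{winding}}$.

For a path on the triangular lattice, put $\int\psi=\sum_p\ell_p\,\psi(p)$, where $\ell_p\in\C$ is the step through $p$. The next relation is due to Smirnov \cite{S06}. We check it as a local identity, valid in any surroundings.

\begin{Proposition}\label{prop:CR}
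The integral of $\psi$ around a triangle vanishes, provided the three tails have a common continuation.
\end{Proposition}
\proof
Up to a common factor, the coefficients $\ell_p$ are the outward normals, say $-\ir$, $\eE^{\ir\pi/6}$ and $\eE^{5\ir\pi/6}$. Let the tails leave upwards through the top vertex. Either one or three curves reach the triangle from outside. If there is one, we may assume that it comes from below. It stops at once or crosses the triangle, and the total coefficient is $\ir\big(-1+2x\cos\frac{\pi(1-\sigma)}3\big)=0$.

If there are three, one of them is continued by the tail and the other two are joined. The term of the lower side contains a crossing, and the other two terms are its smoothings. The coefficients are $-\ir x$, $x\,\eE^{\ir\pi/6-2\pi\ir\sigma/3}=\ir xt^{-1}$ and $x\,\eE^{5\ir\pi/6+2\pi\ir\sigma/3}=\ir xt$. The sum vanishes by the definition of a crossing.
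\eproof

A reflection of the plane exchanges $t$ with $t^{-1}$ and reverses turning angles, so it conjugates all the weights. The \emph{mirror image} of $\sum_p u_p\psi(p)$ is therefore defined as $\sum_p\bar u_p\psi(p')$, with $p'$ the reflection of $p$.

\subsection{Correlation functions}\label{sec:corr}

We work in the upper half-plane, whose boundary we call the wall. For $\im p<0$, we let $\psi(p)$ denote the insertion \emph{at $\bar p$} whose tail passes \emph{under} everything and has weight $\eE^{-\ir\sigma\theta}$. This is the parafermion of the opposite chirality. The two definitions agree on the wall, where the tail leaves straight down. By complex conjugation, Proposition~\ref{prop:CR} holds for the triangles of both half-planes.

As in \cite{IMD26}, $\Q_0(N)$ is the span of the link states on $N$ nodes without defects, modulo the radical of the Gram form. The maps $c_j$ and $c_j^\dag$ remove and create an arch, and $e_j=c_j^\dag c_j$. For our values of $\beta$, the Gram form is positive definite on $\Q_0(N)$ \cite{J83}, and the braid generators $b_j=t+t^{-1}e_j$ are unitary. The eigenvalue of $b_j$ is $\eE^{-2\pi\ir\sigma}$ on the image of $e_j$, and $\eE^{\ir\pi\nu}$ on its kernel.

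Let $\E=(\Z+\frac12)+\ir\sqrt3\,\Z$, a set of midpoints of horizontal edges that includes those of the wall. Take $N$ even and $p_1,\dots,p_N\in\E$ with increasing real parts. Insert $\psi(p_1)\cdots\psi(p_N)$, with tails running straight down through the wall. Each configuration gives a combination of link states on the ends of the tails. We sum over configurations, divide by the partition function and take the infinite-volume limit, which exists by Proposition~\ref{prop:local}. The result is
\begin{equation}
G_N(p_1,\dots,p_N)\in\Q_0(N).
\end{equation}
The \emph{full-plane function} is the limit of $G_N(p_1+\ir\sqrt3\,m,\dots,p_N+\ir\sqrt3\,m)$ as $m\to+\infty$.

By dragging the tails along with the points, we extend $G_N$ to the universal cover of the space of $N$ distinct points of $\C$. When two real parts change order, straightening the tails produces a crossing, in which the tail of the point with the larger imaginary part is on top. Thus a counterclockwise exchange of $p_j$ and $p_{j+1}$ multiplies $G_N$ by $b_j$. We call this property \emph{braid covariance}.

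\section{Transfer matrix and anyonic operators}\label{sec:transfer}

Here we express the insertions as operators, and derive the inequality on which all our norm estimates rest.

\subsection{State spaces}

Consider the strip $0\le\im z\le\sqrt3\,W$, with $W$ large. All estimates are uniform in $W$, which tends to infinity first. Two triangles sharing a horizontal edge form a rhombus. The rhombi are stacked in columns along the lines $\re z\in\frac12\Z$. The columns at half-integer positions end with a single triangle at each wall. Neighbouring columns are separated by a zigzag of $2W$ edges.

The space $\cH_n$ describes such a zigzag together with $n$ tails drawn below the wall. It is the orthogonal sum, over the sets $I$ of occupied edges, of the spaces $\Q_0(n+|I|)$. It has an orthonormal basis of height paths from $1$ to $1$ (see \cite{IMD26}), with $n$ compulsory steps followed by $2W$ optional ones. Operators transfer states from left to right, and the adjoint of a diagram is its mirror image.

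A rhombus acts on two edges by an operator $\Rh$. On the states with one occupied edge, and on those with zero or two, it has the respective blocks
\begin{equation}
\begin{pmatrix}x&x^2\\x^2&x\end{pmatrix},\qquad
\begin{pmatrix}1&x^2c_1\\x^2c_1^\dag&x^2\end{pmatrix}.
\end{equation}
Both are positive definite, because $x<1$, $c_1c_1^\dag=\beta$ and $\beta x^2<1$. So are the operators $D_0$ and $D_1$ of the integer and half-integer columns. We set
\begin{equation}
T=\Lambda^{-1}D_0^{1/2}D_1D_0^{1/2},
\end{equation}
where $\Lambda$ makes the largest eigenvalue on $\cH_0$ equal to $1$. The corresponding unit eigenvector is $\Omega$. The following facts are proved in Appendix~\ref{app:heights}.

\begin{Proposition}\label{prop:local}
\begin{enumerate}
\item[(i)] On every space $\cH_n$ we have $0\le T\le1$.
\item[(ii)] The expectation of a neutral insertion $\cO$ converges as $W\to\infty$. It converges again when $\cO$ is moved away from the wall. This second limit $\av{\cO}$ is invariant under the translations and rotations of the lattice, and is also the limit in large boxes.
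\item[(iii)] Insert a fixed neutral $\cO$ in the middle of $T^{2R}$, at distance at least $R$ from the walls. The result differs in norm from $\av{\cO}T^{2R}$ by $o(1)$ as $R\to\infty$.
\item[(iv)] Let $B$ be a combination of diagrams without tails, acting on $s$ consecutive rhombi of an integer column at distance at least $R$ from the walls. Then
\begin{equation}
\big\|T^R\big(B-\av B\big)T^R\big\|\le C\,\|B\|\,s^{C}R^{-c}.
\end{equation}
\end{enumerate}
\end{Proposition}

\subsection{Rhombus operators}

A \emph{charged operator} on an interval of rhombi is a combination of diagrams on that interval which emit one tail. The tail is carried over all the lower strands to the wall, which is a unitary operation. Such an operator maps $\cH_n$ to $\cH_{n+1}$. There is a second kind, with tails passing under, and everything below applies to it too.

A tail slides over any diagram on the other rhombi. Hence an insertion of $\psi$ on one of the five edges of a rhombus in an integer column amounts to placing, between two factors $T$, the charged operator $\Rh^{-1/2}\widehat\Rh\,\Rh^{-1/2}$. Here $\widehat\Rh$ is the rhombus with the insertion. Linear combinations of these operators are called \emph{rhombus operators}. Their norms do not exceed a constant times their largest coefficient.

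Let rhombus $j\in\Z$ have its top vertex at height $\sqrt3\,j$. Those with $j\le0$ are interpreted by reflection, as in Section~\ref{sec:corr}. Call its vertices $\mathsf n,\mathsf s,\mathsf e,\mathsf w$ according to the compass, and define
\begin{equation}\label{eq:rhombus}
\rho_j=\frac1{\ir\sqrt3}\int_{\mathsf s}^{\mathsf n}\psi,\qquad
\alpha_j=\int_{\mathsf n}^{\mathsf e}\psi,\qquad
\alpha'_j=\int_{\mathsf w}^{\mathsf n}\psi,\qquad
\chi_j=\alpha_j+\alpha_j'-\rho_j.
\end{equation}
An insertion of $\psi$ at a point of $\E$ at height $\sqrt3\,j$ replaces one factor $T$ by an operator $J_j$. Proposition~\ref{prop:CR} gives
\begin{equation}\label{eq:conservation}
J_j=T\alpha_j+\alpha'_jT,\qquad \ir\sqrt3\,(\rho_jT-T\rho_j)=J_j-J_{j-1}.
\end{equation}
The missing half of the Cauchy--Riemann equations would read $\chi_j=0$. To see how $\chi_j$ behaves under rotations, extend the primitive of $\psi$ affinely to each triangle $v$. Its differential is $\psi_v\,\dd z+\chi_v\,\dd\bar z$, where
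\begin{equation}\label{eq:chiv}
\chi_v=\frac13\sum_{p\in\partial v}\ell_p^2\,\psi(p).
\end{equation}
Then $\chi_j=\chi_v+\chi_{v'}$, with $v$ and $v'$ the two halves of the rhombus. Each of $\rho_j$, $\chi_v$ and $J_j$ is its own mirror image in a vertical line. For $\rho_j$, this is also true in a horizontal line.

\subsection{The exchange inequality}

Let $\bar A$ be the mirror image of a charged operator $A$, with its tail again carried down to the wall. Then $A^*=c_*\bar A$, where $c_*$ joins the last two tails. Let $A$ and $A'$ be of the same kind and act on disjoint intervals. Reversing their order changes their product by a crossing of these two tails, and $c_*$ turns this crossing into $\eE^{\pm2\pi\ir\sigma}$. Therefore
\begin{equation}\label{eq:exchange}
A^*A'=c_*\bar AA'=\eE^{\pm2\pi\ir\sigma}c_*A'\bar A=\eE^{\pm2\pi\ir\sigma}\,(\bar A')^*\bar A,
\end{equation}
and the sign depends only on which interval is higher.

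\begin{Proposition}\label{prop:exchange}
Let $A_1,\dots,A_m$ be charged operators of the same kind on disjoint intervals. For every vector $\Phi$,
\begin{equation}\label{eq:ineq}
\Big\|\sum_{j=1}^mA_j\Phi\Big\|^2\le C\,m^{1-2\sigma}\sum_{j=1}^m\Big(\|A_j\Phi\|^2+\|\bar A_j\Phi\|^2\Big).
\end{equation}
\end{Proposition}
\proof
The matrices $M_{jk}=\av{A_j\Phi,A_k\Phi}$ and $M'_{jk}=\av{\bar A_k\Phi,\bar A_j\Phi}$ are positive semidefinite. By \eqref{eq:exchange}, we can number the intervals upwards or downwards so that $M'_{jk}=\eE^{-2\pi\ir\sigma}M_{jk}$ for $j>k$. For $0<\theta<2\pi$, put
\begin{equation}
\widehat w(\theta)=\sum_{r\in\Z}w_r\eE^{\ir r\theta}=2\re\Big(\ir\,\eE^{-\ir\pi\sigma}(1-\eE^{\ir\theta})^{-2\sigma}\Big)=\frac{2\sin(\sigma\theta)}{\big(2\sin\frac\theta2\big)^{2\sigma}}.
\end{equation}
This function is positive and integrable, since $\sigma<\frac12$. So the matrix $(w_{j-k})$ is positive semidefinite. For $r>0$, the coefficient $w_r$ is a real multiple of $\ir\,\eE^{-\ir\pi\sigma}$. Consequently
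\begin{equation}
M_{jk}\,w_{j-k}+M'_{jk}\,\overline{w_{j-k}}=0\qquad\text{for }j\ne k.
\end{equation}
The second term defines a positive semidefinite matrix, by Schur's product theorem. For all $u_1,\dots,u_m\in\C$, we deduce
\begin{equation}\label{eq:weighted}
\int_0^{2\pi}\widehat w(\theta)\Big\|\sum_ju_j\eE^{\ir j\theta}A_j\Phi\Big\|^2\frac{\dd\theta}{2\pi}\le w_0\sum_j|u_j|^2\,(M_{jj}+M'_{jj}).
\end{equation}
On $I=(2\pi-\frac1m,2\pi)$ we have $\widehat w\ge cm^{2\sigma}$. Let $1/u_j$ be the mean of $\eE^{\ir j\theta}$ over $I$, so that $|u_j|\le2$. Then $\sum_jA_j\Phi$ is the mean over $I$ of the vector in \eqref{eq:weighted}. By convexity, its squared norm is at most $Cm^{1-2\sigma}$ times the left side of \eqref{eq:weighted}.
\eproof

In particular, let $A$ be a fixed rhombus operator, or $J$. If $f$ is supported on $m$ integers, then treating $j\ge1$ and $j\le0$ separately gives
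\begin{equation}\label{eq:norm}
\Big\|\sum_jf_jA_j\Big\|\le C\,m^{1-\sigma}\max_j|f_j|.
\end{equation}

\section{Two-point functions in the plane}\label{sec:plane}

We now prove that $\chi$ is smaller in the vacuum than \eqref{eq:norm} allows, whereas $\rho$ saturates this bound.

For rhombus operators $A$ and $B$, the limit of $\av{A_{j+y}\Omega,T^mB_j\Omega}$ far from the walls exists by Proposition~\ref{prop:local}. These limits form a positive semidefinite kernel. So there is a Hilbert space with vectors $[A]$, an operator $0\le T\le1$ and a unitary $U$ commuting with $T$, such that the limit equals
\begin{equation}\label{eq:spectral}
G_{AB}(m,y)=\av{U^y[A],T^m[B]}.
\end{equation}
We write $\tau\in[0,1]$ and $\eE^{\ir k}$ for the spectral variables of $T$ and $U$, and $\mu_A$ for the spectral measure of $[A]$. This is a finite measure, and $G_{AA}(m,y)=\int\tau^m\eE^{-\ir ky}\,\dd\mu_A$.

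For $u=m+\ir\sqrt3\,y\neq0$, \eqref{eq:spectral} is the expectation of $B$ at the origin and $\bar A$ at $u$, with the two tails meeting horizontally. Write $\av{\cdots}_\parallel$ for the expectation in which they meet in the direction of $u$. Passing from one convention to the other changes the turning angle of each tail by $\arg u$. Thus
\begin{equation}\label{eq:phase}
G_{AB}(m,y)=\eE^{-2\ir\sigma\arg u}\,\av{B(0)\bar A(u)}_\parallel,\qquad|\arg u|\le\tfrac\pi2 .
\end{equation}
In the second convention, the two-point function of $\psi$ is invariant under lattice rotations.

\begin{Proposition}\label{prop:sumrule}
We have $\int(1-\tau)^{-1}\dd\mu_\chi<\infty$ and $|G_{\chi\chi}(0,y)|\le C/(1+|y|)$.
\end{Proposition}
\proof
Let $v$ and $v'$ be the two halves of a rhombus, in either order, with spectral measures $\mu_v$ and $\mu_{v'}$. Take two copies of $\chi_v$ separated by $2m\omega=m+\ir\sqrt3\,m$. A rotation by $-\pi/3$ turns them into two copies of $\chi_{v'}$ separated by $2m$. By \eqref{eq:chiv}, this produces a factor $\omega^2$ for each copy. With \eqref{eq:phase}, we obtain
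\begin{equation}
\int(\tau\eE^{-\ir k})^m\,\dd\mu_v=\eE^{2\pi\ir(2-\sigma)/3}\int\tau^{2m}\,\dd\mu_{v'},\qquad m\ge1.
\end{equation}
Multiply by $r^m$, with $r<1$, and sum over $m\ge 1$. Since $\re\frac\zeta{1-\zeta}\ge-\frac12$ in the unit disc, the real part of the left side is at least $-\frac12\|[\chi_v]\|^2$. The angle $2\pi(2-\sigma)/3$ lies between $\pi$ and $7\pi/6$, so its cosine is negative. Letting $r\to1$ shows that $\sum_m\int\tau^{2m}\dd\mu_{v'}$ is finite. This proves the first claim.

The sequence $\int\tau^m\dd\mu_{v'}$ is decreasing and summable, hence at most $C/m$. Now take two triangles at distance $d\ge 10$. After a lattice rotation, they lie on opposite sides of an integer column, both at distance at least $cd$ from it. By the Cauchy--Schwarz inequality in this column, the correlation of their operators \eqref{eq:chiv} is at most the geometric mean of two correlations between mirror images. So it is at most $C/d$.
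\eproof

\begin{Proposition}\label{prop:lower}
Let $f\ge0$ be smooth, compactly supported and equal to $1$ on $[-1,1]$. For large $L$,
\begin{equation}
\Big\|\sum_jf(j/L)\,U^j[\rho]\Big\|\ge cL^{1-\sigma}.
\end{equation}
\end{Proposition}
\proof
We proceed in three steps.\medskip

\emph{1. Negative momenta are rare.} By \eqref{eq:rhombus} and \eqref{eq:conservation}, the vector $[J]=T[\alpha]+[\alpha']$ satisfies
\begin{equation}\label{eq:vectors}
[J]=[\rho]+[\chi]-(1-T)[\alpha],\qquad\ir\sqrt3\,(1-T)[\rho]=(1-U^{-1})[J].
\end{equation}
In the spectral representation, this reads
\begin{equation}
\big(\ir\sqrt3\,(1-\tau)-1+\eE^{-\ir k}\big)[\rho]=(1-\eE^{-\ir k})\big([\chi]-(1-\tau)[\alpha]\big).
\end{equation}
For $-1\le k<0$, the coefficient on the left has imaginary part $\sqrt3(1-\tau)+|\sin k|$. Therefore
\begin{equation}\label{eq:rare}
\mu_\rho(-\varepsilon\le k<0)\le C\int\Big(\frac{\varepsilon}{1-\tau+\varepsilon}\Big)^2\dd\mu_\chi+C\varepsilon^2=o(\varepsilon).
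\end{equation}
The last step uses dominated convergence: the integrand divided by $\varepsilon$ is at most $(1-\tau)^{-1}$, and Proposition~\ref{prop:sumrule} applies.\medskip

\emph{2. The vertical correlations have a fixed phase.} For $y\ge1$, put $\gamma_y=\av{\rho(0)\rho(\ir\sqrt3\,y)}_\parallel$, so that $G_{\rho\rho}(0,y)=\eE^{-\ir\pi\sigma}\gamma_y$. The two insertions are mirror images in a horizontal lattice line. In a box symmetric about this line, fix the heights along the line, including those on both sides of the tail. The weights of the two halves are then complex conjugates. Hence $\gamma_y\ge0$.

Put $\gamma_0=\|[\rho]\|^2/(2\cos\pi\sigma)$. We claim that $\gamma_0>0$. Write $\rho_j$ as an integral along the two right-hand edges of the rhombus, and project $\Rh^{1/2}\rho_j\Omega$ on the states where both edges are empty. Two terms survive, in which a curve arrives from the left and ends on one of these edges. Up to a common phase, their coefficients are $\eE^{\pm\ir\pi(1-\sigma)/6}/\sqrt3$. Without these coefficients, their norms and their scalar product are expectations of local insertions with positive weights. The two phases differ by less than $\pi/2$, so the terms cannot cancel.\medskip

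\emph{3. Factorisation.} Let $\gamma(z)=\sum_{y\ge0}\gamma_yz^y$ for $|z|<1$. Then $2\re(\eE^{-\ir\pi\sigma}\gamma)$ is the Poisson integral of the $k$-marginal of $\mu_\rho$, so it is positive. As the coefficients are real, $|\arg\gamma|\le\frac\pi2-\pi\sigma$. In particular, $\gamma$ belongs to the Hardy space $H^1$. Set
\begin{equation}
s=\frac{1-z}{1+z},\qquad\Psi(s)=s^{1-2\sigma}\gamma(z).
\end{equation}
In the first quadrant, $\arg\Psi$ is a bounded harmonic function, smaller than $\pi$. It vanishes on the real axis, and its boundary values on the imaginary axis are nonnegative. So $\im\Psi\ge0$ there. It follows that $\zeta\mapsto\Psi(\sqrt\zeta)$ is holomorphic off $(-\infty,0]$, is positive on $(0,\infty)$, and has nonnegative imaginary part in the upper half-plane. Such functions have the representation \cite[Theorem~6.2]{SSV12}
\begin{equation}
\Psi(s)=a+a's^2+\int_{(0,\infty)}\frac{s^2}{s^2+r^2}\,\dd\lambda(r),\qquad a,a'\ge0,\quad\lambda\ge0.
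\end{equation}
Stieltjes inversion gives
\begin{equation}
\dd\lambda(r)=\frac2\pi\,\im\Psi(\ir r)\,\frac{\dd r}r=\frac2\pi\,r^{-2\sigma}\re\big(\eE^{-\ir\pi\sigma}\gamma(\eE^{\ir k})\big)\,\dd r,\qquad k=-2\arctan r.
\end{equation}
By \eqref{eq:rare}, we get $\lambda((0,\varepsilon])=o(\varepsilon^{1-2\sigma})$, and then $\Psi(s)=a+o(s^{1-2\sigma})$ as $s\downarrow0$. On the other hand, step 2 gives $\Psi(s)\ge\gamma_0s^{1-2\sigma}$ for $0<s<1$. Hence $a>0$.

Thus $\gamma(z)\sim a\,s^{2\sigma-1}$ as $z\uparrow1$, and Karamata's Tauberian theorem yields $\sum_{y\le L}\gamma_y\ge cL^{1-2\sigma}$. The squared norm in the statement equals $2\cos(\pi\sigma)\sum_{y\ge0}\gamma_y\sum_jf(\frac jL)f(\frac{j+y}L)$, which is at least $cL^{2-2\sigma}$.
\eproof

\section{Scaling limit and conformal blocks}\label{sec:limit}

After recalling the blocks, we show that the lattice functions have holomorphic limits, compute their singularities, and identify them.

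\subsection{Virasoro conformal blocks}

In $\mathcal M(h,h+1)$, the field $\phi_{2,1}$ has weight $\sigma$ and a singular vector at level two. Its square contains the identity and $\phi_{3,1}$, of weight $2\sigma+\nu$. Its $N$-point blocks and their braiding are described in \cite{Fe89,FFK89}; see also \cite{FK15}. We use these results in the following form. There are holomorphic $\Q_0(N)$-valued functions $\cF_N$, for $N=0,2,4,\dots$, on the universal cover of the space of $N$ distinct points, with $\cF_0=1$ and these properties:
\begin{enumerate}
\item[(B1)] $\cF_N$ is braid covariant.
\item[(B2)] As $z_{j+1}\to z_j$, with the points ordered by their real parts, $(z_{j+1}-z_j)^{2\sigma}\cF_N$ tends to $c_j^\dag\cF_{N-2}$, evaluated at the remaining points.
\item[(B3)] $\cF_N$ is M\"obius covariant with weight $\sigma$. In particular, it tends to zero when one point tends to infinity.
\item[(B4)] $\cF_N$ satisfies the BPZ equations
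\begin{equation}\label{eq:BPZ}
\bigg[\frac{h}{h+1}\,\partial_i^2+\sum_{j\ne i}\Big(\frac{\partial_j}{z_j-z_i}-\frac{\sigma}{(z_j-z_i)^2}\Big)\bigg]\cF_N=0,\qquad i=1,\dots,N.
\end{equation}
\end{enumerate}
For instance, $\cF_2$ is $(z_2-z_1)^{-2\sigma}$ times the single link state. With $z_{ij}=z_i-z_j$ and $\zeta=z_{21}z_{43}/(z_{31}z_{42})$, the components of $\cF_4$ along $(12)(34)$ and $(14)(23)$ are \cite{BBK05}
\begin{equation}
\frac{g(1-\zeta)}{(z_{21}z_{43})^{2\sigma}}\quad\text{and}\quad\frac{g(\zeta)}{(z_{41}z_{32})^{2\sigma}},\qquad
g(\zeta)=\zeta^\nu\,\frac{{}_2F_1(2\nu,1-2\nu;4\nu;\zeta)}{{}_2F_1(2\nu,1-2\nu;4\nu;1)}.
\end{equation}

\subsection{Compactness and holomorphicity}

\begin{Proposition}\label{prop:compact}
Let $d_i=\min_{j\ne i}|\re(p_i-p_j)|$. Then $\|G_N(p)\|\le C\prod_id_i^{-\sigma}$. Moreover, the functions $L^{N\sigma}G_N(Lz)$ are equicontinuous on compact subsets of $\{\re z_1<\dots<\re z_N\}$.
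\end{Proposition}
\proof
Let $f_l$ decrease linearly from $f_{j+1}=1$ to $f_{j+d+1}=0$, and vanish beyond. Summing \eqref{eq:conservation} by parts gives
\begin{equation}
J_j=\sum_{l>j}(f_l-f_{l+1})J_l-\ir\sqrt3\sum_{l>j}f_l\,(\rho_lT-T\rho_l).
\end{equation}
We have $\|T^d(1-T)\|\le1/d$. With \eqref{eq:norm} and \eqref{eq:conservation}, we deduce
\begin{equation}\label{eq:pointwise}
\|T^dJ_jT^d\|\le Cd^{-\sigma},\qquad\|T^d(J_j-J_{j'})T^d\|\le C\,|j-j'|^{1-\sigma}/d.
\end{equation}
The function $G_N$ is a matrix element of a product of operators $J$ and powers of $T$. The first bound gives the stated estimate, and the second gives continuity under vertical moves. A horizontal step inserts a factor $1-T$ next to a power of $T$ of order $L$, which costs $C/L$.
\eproof

\begin{Proposition}\label{prop:chi}
Let $R=\lceil\sqrt L\,\rceil$, and let $|f_j|\le1$ be supported on an interval of length $O(L)$. Then
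\begin{equation}
\Big\|\sum_jf_j\,\chi_j\,T^R\Big\|\le CL^{1-\sigma-c}.
\end{equation}
\end{Proposition}
\proof
The terms with $|j|\le 2R$ contribute at most $CR^{1-\sigma}$, by \eqref{eq:norm}. By symmetry, it remains to treat $j>2R$. Group these terms into $m\le CL/s$ blocks $A_l$ of at most $s$ consecutive rhombi. The operator $B_l=A_l^*A_l+\bar A_l^*\bar A_l$ has no tail, and its norm is at most $Cs^2$. Proposition~\ref{prop:sumrule} gives $\av{B_l}\le Cs\log s$.

Choose $s=\lceil L^\eta\rceil$, with $\eta>0$ so small that the error in Proposition~\ref{prop:local}(iv) is bounded. Then $\|T^RB_lT^R\|\le Cs\log s$. Apply \eqref{eq:ineq} to the vectors $\Phi=T^R\Phi'$. The square of the norm to be estimated is at most $Cm^{2-2\sigma}s\log s\le CL^{2-2\sigma}s^{2\sigma-1}\log s$, and $2\sigma<1$.
\eproof

Let $\mathcal U_N$ be the set of $z\in\C^N$ with $z_i\ne z_j$ and $z_i\ne\bar z_j$ for $i\ne j$. Let $\varphi$ be smooth and supported in a small polydisc of $\mathcal U_N$, over which we fix the routes of the tails. Define
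\begin{equation}
\cG_L(\varphi)=3^{N/2}L^{N(\sigma-2)}\sum_{p\in\E^N}\varphi(p/L)\,\cO(p).
\end{equation}
Here $\cO(p)$ is a fixed power of $T$ with $\psi(p_1),\dots,\psi(p_N)$ inserted. It covers a slab extending at least $L$ columns beyond the support on each side.

\begin{Proposition}\label{prop:weak}
There is an integer $q$ such that
\begin{equation}
\|\cG_L(\varphi)\|\le C\|\varphi\|_{C^q},\qquad\|\cG_L(\bar\partial_i\varphi)\|\le CL^{-c}\|\varphi\|_{C^q},\qquad i=1,\dots,N.
\end{equation}
The constants remain uniform when the support is translated away from the wall.
\end{Proposition}
\proof
By Fourier expansion, we may assume that $\varphi=\prod_l\varphi_l(z_l)$. Fix the columns of all the insertions and sum over their vertical positions. The result is a unitary braid times a product of powers of $T$ and of $N$ sums of rhombus operators. Each sum has norm $O(L^{1-\sigma})$ by \eqref{eq:norm}, and there are $O(L^N)$ choices of columns. This gives the first bound. It also holds if some $\psi$ is replaced by another rhombus operator.

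Next, multiply the second relation in \eqref{eq:conservation} by $L\varphi_i(p/L)$ and sum by parts in both directions. Using the first relation and \eqref{eq:rhombus}, we find
\begin{equation}
\sum 2(\bar\partial\varphi_i)\,\psi=\sum\big((\partial+\bar\partial)\varphi_i\big)\,\chi+\big(\text{rhombus operators with coefficients }O(1/L)\big).
\end{equation}
This identity remains valid in the presence of the other insertions, because Proposition~\ref{prop:CR} is local. The last term contributes $O(1/L)$, by the first bound. In the sum with $\chi$, the columns within $2R$ of another insertion contribute $O(R/L)$. In all other columns, the sum of the $\chi_j$ is preceded by $T^R$, and Proposition~\ref{prop:chi} gains a factor $L^{-c}$.
\eproof

Take a sequence $L\to\infty$ along which all the functions $L^{N\sigma}G_N(Lz)$ converge, both as distributions on the cover of $\mathcal U_N$ and locally uniformly where the real parts are distinct. Such a sequence can be extracted from any given one. The limits $F_N$ are braid covariant, and they are holomorphic on the cover of $\mathcal U_N$ by Weyl's lemma. Since the monodromy is unitary, $\|F_N\|$ is single-valued, and
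\begin{equation}\label{eq:bound}
\|F_N(z)\|\le C\prod_i\Big(\min_{j\neq i}|\re(z_i-z_j)|\Big)^{-\sigma}.
\end{equation}
The same applies to the full-plane functions, for which there is no restriction $z_i\ne\bar z_j$.

Fix all the points except $z_i$, off the wall and with distinct real parts. The right side of \eqref{eq:bound} is locally integrable in $z_i$, because $2\sigma<1$. The mean value inequality then gives
\begin{equation}\label{eq:growth}
\|F_N\|=O(|z_i-\zeta|^{-2\sigma})\ \text{ near }\zeta\in\{z_j,\bar z_j\},\qquad\|F_N\|=O(|z_i|^{-\sigma})\ \text{ as }z_i\to\infty.
\end{equation}
There is no monodromy around $\bar z_j$, so that singularity is removable.

Now put $u=z_{j+1}-z_j$, and keep the midpoint $w$ of the pair as the other coordinate. Split $F_N=F'+F''$ along the image and the kernel of $e_j$. By braid covariance, $u^{2\sigma}F'$ and $u^{-\nu}F''$ are single-valued \emph{even} functions of $u$. By \eqref{eq:growth}, the first is bounded and the second is $O(|u|^{-2\sigma-\nu})$. Since $2\sigma+\nu=1+\frac2h<2$, we conclude that
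\begin{equation}\label{eq:local}
u^{2\sigma}F'\ \text{ and }\ u^{-\nu}F''\ \text{ are holomorphic at }u=0.
\end{equation}
By (B1) and (B2), the blocks $\cF_N$ have the same property.

\subsection{The operator product expansion}

\begin{Proposition}\label{prop:OPE}
There is a constant $K$, depending only on $h$, such that $u^{2\sigma}F_N\to K\,c_j^\dag F_{N-2}$ as $u\to0$. This holds in the full plane, and in the half-plane for $\im w>0$. For $\im w<0$, it holds with $\bar K$.
\end{Proposition}
\proof
Choose smooth radial functions $\varphi$ and $\varphi'$ of integral $1$, supported in $|z|\le1$ and in $1\le|z|\le2$ respectively. Write $\varphi_d(z)=d^{-2}\varphi(z/d)$. For $p_0\in\E$, consider the neutral insertion
\begin{equation}
\Gamma_d=3\sum_{p,p'\in\E}\varphi_d(p-p_0)\,\varphi'_d(p'-p)\,(p'-p)^{2\sigma}\,c_*\,\psi(p)\psi(p').
\end{equation}
The summand is single-valued. We view $\Gamma_d$ as an operator, by inserting it in the middle of $T^{2M}$, where $20d\le M\le\im p_0$.

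Let $1\le\lambda\le2$. The function $\varphi_\lambda-\varphi$ is radial with integral zero, so its Cauchy transform has compact support. For $\varphi'_\lambda-\varphi'$, the Cauchy transform also vanishes near the origin. The factor $(z'-z)^{2\sigma}$ is holomorphic. Hence the test function of $\Gamma_{\lambda d}-\Gamma_d$, at scale $d$, is a sum of $\bar\partial$-derivatives of smooth functions with compact support off the diagonal. A partition of unity and Proposition~\ref{prop:weak} give $\|\Gamma_{\lambda d}-\Gamma_d\|\le Cd^{-c}$.

These errors are summable over dyadic scales. For fixed $d_0$, Proposition~\ref{prop:local}(iii) then yields
\begin{equation}\label{eq:Gamma}
\big\|\Gamma_d-\av{\Gamma_{d_0}}T^{2M}\big\|\le Cd_0^{-c}+o(1)\qquad\text{as }M\to\infty,
\end{equation}
uniformly in $d_0\le d\le M/20$. In particular, $\av{\Gamma_d}$ is a Cauchy sequence. Call its limit $\beta K$.

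Take $p_0$ nearest to $Lw$, and let $M=20d$ be a small multiple of $L$, so that the slab contains no other point. By \eqref{eq:pointwise}, the other insertions contribute operators whose norms multiply to $O(L^{-(N-2)\sigma})$. So \eqref{eq:Gamma} shows that the average of $u^{2\sigma}c_jF_N$ against the two radial weights equals $\beta KF_{N-2}$. By \eqref{eq:local} and the mean value property, this average is the value at $u=0$. Finally, $F'=\beta^{-1}c_j^\dag c_jF_N$. For $\im w<0$, all the weights of the pair are conjugated.
\eproof

\subsection{Convergence of the correlation functions}

We can now prove the main result.

\begin{Theorem}\label{thm:main}
For each $h\ge4$, there is a constant $K>0$ with the following property. Let $N$ be even, and let $z_1,\dots,z_N\in\C$ satisfy $\re z_1<\dots<\re z_N$. If $p_i\in\E$ and $p_i/L\to z_i$ as $L\to\infty$, then
\begin{equation}\label{eq:main}
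\lim_{L\to\infty}L^{N\sigma}\,G_N(p_1,\dots,p_N)=K^{N/2}\,\cF_N(z_1,\dots,z_N).
\end{equation}
The convergence is locally uniform. The same formula, with the same $K$, holds for the full-plane functions. In particular, the limits are holomorphic and M\"obius covariant, and they satisfy the BPZ equations \eqref{eq:BPZ}.
\end{Theorem}
\proof
We begin with the full plane, and show by induction on $N$ that every subsequential limit $F_N$ equals $K^{N/2}\cF_N$. For $N=0$, both are $1$. Fix $z_2,\dots,z_N$ with distinct real parts, and consider $F_N-K^{N/2}\cF_N$ as a function of $z_1$. It is holomorphic with unitary monodromy, so its norm is subharmonic on $\C\setminus\{z_2,\dots,z_N\}$. By \eqref{eq:growth} and (B3), this norm tends to zero at infinity.

Near a point $z_j$, braid covariance lets us take the two colliding points to be neighbours. The coefficients of $u^{-2\sigma}$ cancel, by Proposition~\ref{prop:OPE}, (B2) and the induction hypothesis. By \eqref{eq:local}, what remains is $O(|u|^{2-2\sigma}+|u|^\nu)$, which tends to zero. The maximum principle shows that the difference vanishes. As $K$ does not depend on the subsequence, this proves \eqref{eq:main} in the plane.

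For two points on a horizontal line, we obtain
\begin{equation}
m^{2\sigma}\av{[J],T^m[J]}\longrightarrow\beta K,
\end{equation}
so $K$ is real and nonnegative. Suppose that $K=0$. Then $\|T^m[J]\|=o(m^{-\sigma})$. We also have $\|T^m[\chi]\|=O(m^{-1/2})$ by Proposition~\ref{prop:sumrule}, and $\|T^m(1-T)[\alpha]\|=O(1/m)$. Hence $\|T^m[\rho]\|=o(m^{-\sigma})$, by \eqref{eq:vectors}. Let $\Phi_L$ be the vector of Proposition~\ref{prop:lower}. The second relation in \eqref{eq:vectors}, a summation by parts and \eqref{eq:norm} give $\|(1-T)\Phi_L\|\le CL^{-\sigma}$. For $m=\lfloor\varepsilon L\rfloor$, it follows that
\begin{equation}
\|\Phi_L\|\le\|T^m\Phi_L\|+m\,\|(1-T)\Phi_L\|\le o(L^{1-\sigma})+C\varepsilon L^{1-\sigma}.
\end{equation}
For small $\varepsilon$, this contradicts Proposition~\ref{prop:lower}. Therefore $K>0$.

Since $K=\bar K$, the same induction applies in the half-plane when $z_2,\dots,z_N$ are off the wall, because the points $\bar z_j$ are removable singularities. Points on the wall are reached by the continuity established in Proposition~\ref{prop:compact}.
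\eproof

\section{Boundary operators of the ADE models}\label{sec:boundary}

For points on the wall there are no crossings and no phases, and Theorem~\ref{thm:main} becomes a statement about ordinary partition functions.

Take any ADE diagram with Coxeter number $h\ge4$, and a closed path $\boldsymbol a=(a_0,a_1,\dots,a_N=a_0)$ on it. Let the height along the wall change from $a_{i-1}$ to $a_i$ at the points $p_1<\dots<p_N$. Denote by $Z_{\boldsymbol a}(p)/Z$ the infinite-volume ratio of the partition function with weights \eqref{eq:weights} to the one with constant boundary height $a_0$. Each change is the dilute analogue of a boundary operator of type $\frac12$ in \cite{IMD26}.

Define a linear form $\ell_{\boldsymbol a}$ on link states as follows. It vanishes unless the heights $a_i$ agree within each region of the link state. In that case, it is the product over the arches of $(S_{\rm in}/S_{\rm out})^{1/2}$, where the labels refer to the heights just inside and outside the arch.

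\begin{Corollary}
If $p_i/L\to y_i$ with $y_1<\dots<y_N$, then
\begin{equation}
L^{N\sigma}\,\frac{Z_{\boldsymbol a}(p)}{Z}\longrightarrow K^{N/2}\,\ell_{\boldsymbol a}\big(\cF_N(y_1,\dots,y_N)\big),
\end{equation}
and the limit solves \eqref{eq:BPZ}. In the loop model, the relative weight of the configurations with one curve joining two points $p,p'$ of the wall is asymptotic to $K\,|p-p'|^{-(h+3)/2h}$.
\end{Corollary}
\proof
A curve joining two points of the wall turns by $\pi$ around the region it encloses. Summing over heights therefore gives each configuration its loop weight, times the value of $\ell_{\boldsymbol a}$ on its link state. The form $\ell_{\boldsymbol a}$ is a component of the homomorphism from link states to the module of height paths from $a_0$ to $a_0$. This module is a direct sum of irreducible modules \cite[Theorem~1]{IMD26}, so $\ell_{\boldsymbol a}$ descends to $\Q_0(N)$. Thus $Z_{\boldsymbol a}(p)/Z=\ell_{\boldsymbol a}(G_N(p))$, and Theorem~\ref{thm:main} applies. The last statement is the case $N=2$ of the theorem.
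\eproof

\section{Conclusion}\label{sec:conclusion}

For every central charge of the unitary series beyond the Ising value, we have exhibited a lattice operator whose multipoint functions converge to Virasoro conformal blocks. The lattice difference equation becomes $\bar\partial\psi=0$. The two eigenvalues of the Temperley--Lieb braiding become the two local exponents of the level-two singular-vector equation. Since points in the lower half-plane carry the opposite chirality, the theorem also covers mixed correlations of the two parafermions, and it proves the method of images for them.

Several questions are left open. We have not computed $K$, and we have not treated the height operators of Pasquier. Our result concerns the dilute models, and does not establish the limit of the particular square-lattice relations of \cite{IMD26}. For the unitary square-lattice models with $h\ge4$, the parafermion has spin at least $\frac12$, where the argument of Proposition~\ref{prop:chi} gives no gain. For non-unitary models, the Gram form is indefinite, and a substitute for reflection positivity would be needed.

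\appendix
\section{Estimates for the height model}\label{app:heights}

This appendix proves Proposition~\ref{prop:local}. The only external input specific to the model is the following result of \cite[Theorem~1]{DGPS21}. For $\beta\in[1,2]$ and $x$ as in Section~\ref{sec:def}, there is $c>0$ such that, for every $r>1$ and every loop configuration outside the hexagonal annulus of radii $r$ and $2r$, the annulus contains a loop surrounding its centre with conditional probability at least $c$.

\paragraph{Monotonicity.}
For $A_{h-1}$, each triangle satisfies $w(\eta\vee\eta')\,w(\eta\wedge\eta')\ge w(\eta)\,w(\eta')$. It suffices to check this when $\eta$ and $\eta'$ arise from a common configuration by raising two different heights by one. Both results are admissible only if these two heights have the same value $a$, and the third is $a$ or $a+1$. The inequality then reads $x^2S_{a+1}/S_a\le1$ or $x^2S_a/S_{a+1}\le1$. Both hold, since these ratios are at most $\beta$. So the model is a Markov field to which the FKG inequality, monotonicity in the boundary heights and the four functions theorem \cite{AD78} apply.

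\paragraph{Circuits.}
There is a constant $\lambda$ with the following property, for all $r\ge2$. Given any heights outside a ball of radius $\lambda r$, with probability at least $c$ a circuit of height $h-1$ surrounds the concentric ball of radius $r$. The same holds for height $1$.

By monotonicity, we may take boundary height $1$, so that the domain walls form the loop model with empty boundary condition. By the quoted theorem, $h$ disjoint annuli each contain a surrounding loop with probability at least $c^h$. Given the loops, the heights follow a Markov chain towards the interior, with transition probabilities $S_b/(\beta S_a)$. Its first $h-2$ steps all go up with a fixed positive probability, and this produces the circuit. The case of height $1$ follows from the symmetry $a\mapsto h-a$.

\paragraph{Proof of (ii).}
Couple the lowest boundary condition on a ball of radius $R$ monotonically with any other, revealing heights from the outside. The two configurations can be made to agree inside the outermost circuit of height $h-1$ of the lower one. There are of order $\log(R/r)$ scales at which to find such a circuit. Hence
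\begin{equation}\label{eq:mixing}
\text{the laws in the ball of radius $r$ differ by at most }C(r/R)^c\text{ in total variation.}
\end{equation}
So there is a unique limit in the plane, and it has all the symmetries of the lattice. The limit $W\to\infty$ exists by monotonicity, as the walls have the lowest height. Pairing $G_N$ with a link state closes the tails and gives a neutral insertion, so $G_N$ is well defined.

\paragraph{Proof of (i).}
The space $\cH_n$ is a sum of copies of the height spaces with lower wall at height $a$ and upper wall at height $1$. Let $\Lambda_a$ be the Perron--Frobenius eigenvalue of $D_0D_1$ in this sector. Take a piece of the strip of length $M$. Let $\xi$ be a boundary condition equal to $a$ at the bottom and $1$ at the top, and let $\xi'=a+1-\xi$. Both partition functions grow like $\Lambda_a^M$. The four functions theorem gives
\begin{equation}
Z(\xi)\,Z(\xi')\le Z(\xi\vee\xi')\,Z(\xi\wedge\xi').
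\end{equation}
Except on the two short sides, the boundary conditions on the right are the constants $a$ and $1$. A constant boundary condition gives the loop partition function, whatever its value. So the right side is $O(\Lambda^{2M})$, and $\Lambda_a\le\Lambda$.

\paragraph{Proof of (iii).}
In the height basis, $D_0$ and $D_1$ have nonnegative entries. Write $T^{2R}=D_0^{1/2}XD_0^{1/2}$. Write the same slab with $\cO-\av\cO$ inserted as $D_0^{1/2}X'D_0^{1/2}$. Each entry of $X'$ is the entry of $X$ times a conditional expectation of the function that represents $\cO-\av\cO$. If this function lives on a box of size $r$ and is bounded by $Y$, then \eqref{eq:mixing} gives $|X'|\le\varepsilon X$ entry by entry, with $\varepsilon=CY(r/R)^c$. The squared norm of $D_0^{1/2}X'D_0^{1/2}$ is the spectral radius of $X'^*D_0X'D_0$. This is at most $\varepsilon^2$ times the spectral radius of $XD_0XD_0$, which is at most $1$ by (i).

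\paragraph{Proof of (iv).}
By the previous paragraph, it suffices to show that the function representing $B$ on a centred rectangular box of size $10(s+h)$ is bounded by $C\|B\|s^C$. Fix the heights on the boundary of the box. Its left and right halves define vectors $u_1$ and $u_2$ in the central column. Each $Z_{ij}=\av{u_i,u_j}$ is a partition function in the same box, with the boundary heights of half $i$ on one side and of half $j$ on the other. Let $P_{ij}$ be the corresponding probability measure. The value of the function satisfies
\begin{equation}
\frac{|\av{u_2,Bu_1}|}{Z_{12}}\le\|B\|\,\frac{\sqrt{Z_{11}Z_{22}}}{Z_{12}}.
\end{equation}

Fix a mirror-symmetric configuration $\eta$ on the vertices of the central column, as follows. Starting from either end, it is constant for $h$ rows, then decreases to $1$ and stays there. This is compatible with both halves. By the Markov property, $Z_{ij}P_{ij}(\eta)$ has the form $z_iz_j$. Hence
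\begin{equation}\label{eq:crossratio}
\frac{Z_{11}Z_{22}}{Z_{12}^2}=\frac{P_{12}(\eta)^2}{P_{11}(\eta)\,P_{22}(\eta)}.
\end{equation}
Remove a bounded piece at each end of the column. Divide the rest into $O(\log 2s)$ intervals, each contained in a ball of some radius $r\ge 2$ whose enlargement to radius $\lambda r$ lies in the box. Impose height $1$ on these intervals one after the other.

At each step, consider the conditional probability computed in the enlarged ball, with boundary height $1$ and the earlier constraints in force. It does not depend on $i$ and $j$. By monotonicity, it is an upper bound for the conditional probability under $P_{ij}$. Multiplied by $c$, it is also a lower bound. Indeed, a circuit of height $1$ surrounds the interval with probability at least $c$, and monotonicity applies inside the outermost such circuit. The two end pieces cost a bounded factor, since they can be imposed by changing a bounded number of heights. So the three probabilities in \eqref{eq:crossratio} agree up to a factor $Cs^{C}$, which ends the proof.

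\end{document}
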